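\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\OO{{\mathcal O}}
\def\VV{{\mathcal V}}
\def\GL{{\rm GL}}
\def\Jac{{\rm Jac}}
\def\Cl{{\rm Cl}}
\def\Pic{{\rm Pic}}
\def\Sel{{\rm Sel}}
\def\Frac{{\rm Frac}}
\def\Prob{{\rm Prob}}
\def\div{{\rm div}}
\def\ord{{\rm ord}}
\def\rk{{\rm rk}}
\def\sep{{\rm sep}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\begin{document}

\title{Sharp bounds on torsion in class groups of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the class group of a curve of genus $g$ and gonality $n$ over $\F_q$ can be generated by $(2+o(1))\,g/\log_q(g/n)$ elements as $g/n\to\infty$, uniformly in $q$ and $n$ (the trivial bound being $2g$). The constant $2$ is best possible. The case of bounded $n$ answers, over function fields and for every prime $\ell$, a question of Brumer and Silverman on the $\ell$-ranks of class groups. We deduce: 1) a bound for Selmer ranks of elliptic curves over $\F_q(t)$ of the same order as Brumer's bound for their Mordell--Weil ranks; 2) a lower bound, linear in the genus, for the gonality of a curve whose Jacobian has all of its $\ell$-torsion rational; and 3) a bound for the number of generators of the torsion of Jacobians over $\Q$.
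\end{abstract}

\section{Introduction}

By genus theory, the class group of a quadratic field of absolute discriminant $D$ has $2$-rank at most $(1+o(1))\log D/\log\log D$, and this is sharp. Brumer and Silverman~\cite{BS} asked whether
\begin{equation}\label{BSq}
\rk_\ell\,\Cl(K)\ll_{n,\ell}\frac{\log D}{\log\log D}
\end{equation}
for every prime $\ell$ and all fields $K$ of a given degree $n$. This is the precise form of the well-known conjecture that $|\Cl(K)[\ell]|\ll D^\epsilon$ (see~\cite{PTW}), which asks only for $o(\log D)$ on the right side. For work towards it we refer to Ellenberg and Venkatesh~\cite{EV}, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman, and Zhao~\cite{BSTTTZ}, Chan and Koymans~\cite{CK}, and Frei, Sofos, and Widmer~\cite{FSW}.

The same question arises over function fields. Let $C$ be a curve (always smooth, projective, and geometrically irreducible) of genus $g$ over $\F_q$, with a map of degree $n$ to $\P^1$, and write $\Cl(C)=\Pic^0(C)(\F_q)$. The discriminant is then $D=q^{2g-2+2n}$, so that (\ref{BSq}) predicts a rank of size $O(g/\log g)$, against the trivial bound $2g$. It is shown in~\cite[\S7]{BSTTTZ} that $|\Cl(C)[2]|\le (q^{g+1}-1)/(q-1)$ whatever the value of $n$, and that $|\Cl(C)[2]|\ll_n q^{(1-1/n)g}$. Gillibert, Hallouin, and Levin~\cite{GHL} improved the known bounds for $(n,\ell)=(2,3)$ and $(3,2)$ over small fields, and Cascudo, Cramer, and Xing~\cite{CCX} obtained bounds for general curves from the Weil pairing. All of these bounds on the rank are linear in $g$.

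In this paper we prove (\ref{BSq}) over function fields, with the optimal constant and without fixing the degree. Throughout, $p$ denotes the characteristic of $\F_q$.

\begin{theorem}\label{main}
Let $C$ be a curve of genus $g$ over $\F_q$ having a map of degree $n$ to $\P^1$ over $\F_q$. Then for every prime $\ell$,
$$\rk_\ell\,\Cl(C)\le (2+o(1))\,\frac{g}{\log_q(g/n)},$$
where $o(1)$ depends only on $g/n$ and tends to $0$ as $g/n\to\infty$. For $\ell=p$, the constant $2$ may be replaced by $1$.
\end{theorem}

Since the bound does not involve $\ell$, it also bounds the number of generators of $\Cl(C)$. For fixed $q$ and $n$ it reads
$$\rk_\ell\,\Cl(C)\le(1+o(1))\frac{\log D}{\log\log D}.$$
Thus, asymptotically, no prime and no degree can produce larger ranks than genus theory does for quadratic fields. But the theorem gives rank $o(g)$ as soon as the gonality is $o(g)$. For smooth plane curves, for example, it gives $(4+o(1))\,g/\log_q g$.

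The constant $2$ cannot be improved, whether $n$ is small or large:

\begin{theorem}\label{sharp}
Fix an odd $q$. For every large integer $a$ and every integer $i\ge0$, there is a curve $C$ over $\F_q$ with a map of degree $n=2q^{ai}$ to $\P^1$ such that, as $a\to\infty$ and uniformly in $i$,
$$g/n\sim \tfrac14\, q^{2a}\qquad\mbox{and}\qquad \rk_2\,\Cl(C)\sim\frac{2g}{\log_q(g/n)}.$$
\end{theorem}

Fixing $a$ and letting $i$ grow, we see also that the rank can be linear in $g$ when $g/n$ stays bounded.

Our first application is to elliptic curves. Using the explicit formula, Brumer~\cite[Proposition~6.9]{Br} proved that an elliptic curve over $\F_q(t)$ with conductor of degree $N$ has rank $O(N/\log_q N)$, and Ulmer~\cite{Ul} showed that this order is attained. The explicit formula does not see the Tate--Shafarevich group. Theorem~\ref{main} yields a bound of the same order for the whole Selmer group:

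\begin{theorem}\label{selmer}
Let $p\ge5$, and let $E$ be an elliptic curve over $\F_q(t)$ with conductor of degree $N\ge2$. Then $\dim\Sel_\ell(E)\ll_\ell N/\log_qN$ for every prime $\ell\ne p$.
\end{theorem}

Next, a hyperelliptic Jacobian over $\F_q$, with $q$ odd and $g\ge2$, can have all of its $2$-torsion rational only if $2g+2\le q+1$. Nearly the same restriction holds for all curves and all primes. We also obtain a statement over $\Q$.

\begin{theorem}\label{gon}
Let $C$ be a curve of genus $g$ and gonality $n$.
\begin{itemize}
\item[{\rm (a)}] If $C$ is defined over $\F_q$, and all of $\Jac(C)[\ell]$ is rational over $\F_q$ for some prime $\ell\ne p$, then $n\gg_\epsilon g/q^{1+\epsilon}$.
\item[{\rm (b)}] If $C$ is defined over $\Q$ and has good reduction at an odd prime $p$, then $\Jac(C)(\Q)_{\rm tors}$ can be generated by $(2+o(1))\,g/\log_p(g/n)$ elements as $g/n\to\infty$.
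\end{itemize}
\end{theorem}

The proof of Theorem~\ref{main} for $\ell\neq p$ sets two results against each other. Let $t:C\to\P^1$ have degree $n$, and let $\VV$ be a vector bundle on $C$ with Euler characteristic $-\mu<0$. A section of a twist of $\VV$ by an $\ell$-torsion class may be viewed as a tuple of algebraic functions of $t$, with one vector for each of the $n$ branches of $C$. Its {\it jet} consists of their derivatives of order less than $k$.

The first result (Theorem~\ref{ode}) is geometric. It says, roughly, that if $\mu\log k>2g\log\ell$, then the sections of all of these twists satisfy one common algebraic differential equation. We prove it by estimating a determinant, as in the method of Bombieri and Pila~\cite{BP}, but our determinant is formed from polynomials in jets, weighted by the order of differentiation. Such weights come from the jet differentials of Green and Griffiths~\cite{GG}. The factor $\log k$ that they produce, and the idea of treating the exponents as random variables, are familiar from Demailly's work~\cite{Dem} on entire curves. The essential point here is that the ambiguity of the $\ell$-th roots costs only about $\log\ell$ for each of the roughly $2g$ points of ramification, with no factor of $\log k$.

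The second result (Theorem~\ref{dense}) uses the finite field. It says that if $\Cl(C)[\ell]$ has slightly more than $q^\mu$ elements, then for a random $\VV$ there is no such equation, even with $k$ almost as large as $g/n$. This is a second moment argument in the spirit of Rogers~\cite{Ro}. Both results rest on differentiation with respect to $t$, and we obtain nothing towards (\ref{BSq}) for number fields.

We estimate the determinants locally in Section~2, and prove the two results just described in Sections~3 and~4. In Section~5 we combine them, and treat $\ell=p$ by a short separate argument. Theorem~\ref{sharp} is proved in Section~6, and Theorems~\ref{selmer} and~\ref{gon} in Section~7.

\section{Determinants of jets at a branch point}

In this section we bound from below the valuation of a determinant of jets at one place. We fix integers $n,r\ge1$ and $k,L\ge2$, a prime $\ell$, and an algebraically closed field $\kappa$ of characteristic different from $\ell$.

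\subsection{Weighted polynomials}

We consider polynomials in the variables
$$x_{i,a,j}\qquad(1\le i\le n,\quad 1\le a\le r,\quad 0\le j<k).$$
We say that $x_{i,a,j}$ belongs to {\it branch} $i$ and has {\it weight} $L+j$. Fix integers $m_1,\dots,m_n\ge0$, and let $V$ be the span of the monomials whose weight in branch $i$ is at most $m_i$ for every $i$. The field of coefficients will be clear from the context. Let $V_m\subset V$ be the span of those monomials of total weight at most $m$, and put $M(m)=\dim V_m$.

An invertible linear substitution is called {\it triangular} if it replaces each $x_{i,a,j}$ by a combination of the $x_{i,a',j'}$ with the same $i$ and with $j'\le j$. Such a substitution preserves every $V_m$.

Put $\theta=e^{-1/k}$. A {\it random monomial} is a monomial in all the variables, chosen with probability proportional to $\theta^{\rm weight}$. Its exponents are independent, and that of a variable of weight $w$ is geometrically distributed with ratio $\theta^w$. Hence its expected degree in any one branch is $rT$, where
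$$T=\sum_{j=0}^{k-1}\frac1{e^{(L+j)/k}-1}.$$
Let $\pi_i$ be the probability that its weight in branch $i$ is at most $m_i$, and set
\begin{equation}\label{lambda}
\lambda_i=\log\ell+\frac1k+\frac{4r}L+2\log\frac1{\pi_i}.
\end{equation}

\begin{lemma}\label{prob}
\begin{itemize}
\item[{\rm (a)}] We have $T\ge k\,(\log(k/L)-\frac12)$.
\item[{\rm (b)}] We have $\log(1/\pi_i)\le 2rk$. If $m_i\ge 2rk^2L$, then $\log(1/\pi_i)\le1/L$.
\item[{\rm (c)}] Conditionally on lying in $V$, a random monomial has expected degree at most $rT$ in each branch.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $1/(e^u-1)\ge 1/u-1/2$. For (b), the contribution of the monomial $1$ to $\pi_i$ gives
$$\log(1/\pi_i)\le -r\sum_{w\ge1}\log(1-e^{-w/k})\le\zeta(2)\,rk.$$
The expected weight in one branch is at most $rk^2$, so if $m_i\ge2rk^2L$ then $\pi_i\ge1-1/(2L)$ by Markov's inequality. For (c), the degree is an increasing function of the independent exponents, while lying in $V$ is a decreasing event. The two are negatively correlated by Harris's inequality~\cite{Ha}.
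\end{proof}

It is convenient to average over $m$. For a function $f$ of $m\ge0$, we write
$$\langle f\rangle=\sum_{m\ge0}\theta^mf(m)\Big/\sum_{m\ge0}\theta^mM(m).$$
If $f(m)$ is the sum of some quantity over the monomials in $V_m$, and this quantity does not depend on $m$, then $\langle f\rangle$ is its expectation for a random monomial conditioned to lie in $V$.

\subsection{The local estimate}

On a separable closure of $\kappa(t)$ or of $\kappa((t))$, let $D^j$ denote the Hasse derivatives with respect to $t$, so that $f\mapsto f(t+\varepsilon)=\sum_jD^jf\cdot\varepsilon^j$ is a ring homomorphism. The {\it jet} of a tuple $y=(y_1,\dots,y_n)$ of vectors of length $r$ is the point $x_{i,a,j}=D^jy_{i,a}$.

Consider finitely many finite separable extensions $K_P$ of $\kappa((t))$, of total degree $n$, with valuation rings $\OO_P$. Let $\sigma_1,\dots,\sigma_n$ be all of their embeddings into $\kappa((t))^\sep$, where $\sigma_i$ is defined on $K_{P(i)}$. Let $\nu$ be the valuation with $\nu(t)=1$, and let $d_i$ be the valuation of the image under $\sigma_i$ of the different of $K_{P(i)}$. By a {\it local section} we mean a tuple
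$$y_i=\zeta_i\,\sigma_i(b_{P(i)})\qquad(1\le i\le n),\qquad\mbox{where } b_P\in\OO_P^{\,r}\mbox{ and }\zeta_i^\ell=1.$$

\begin{proposition}\label{local}
For each $m\ge0$ choose $M(m)$ local sections, the choice being the same for all $m\ge\sum m_i$. Let $\Delta_m$ be the determinant obtained by evaluating the monomials in $V_m$ at their jets. Then
\begin{equation}\label{localeq}
\langle\nu(\Delta_m)\rangle\ge\sum_{i=1}^nd_i\Big(\frac{rT}2-k\lambda_i\Big).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{local} in characteristic zero}

For each $m$ we will find a basis of $V_m$ whose members take integral values on the jets of all local sections. If the matrix expressing this basis in terms of monomials has determinant of valuation $-\gamma(m)$, then $\nu(\Delta_m)\ge\gamma(m)$. It therefore suffices to bound $\langle\gamma\rangle$ from below.

We first dispose of the unramified branches. Write $V=V'\otimes V''$, where $V'$ involves the ramified branches and $V''$ the others. The monomials in $V''$ already take integral values. Given bases for the spaces $V'_m$, we obtain one for $V_m$ by multiplying each monomial in $V''$, of weight $w$ say, by the basis of $V'_{m-w}$. The numerator and denominator of $\langle\gamma\rangle$ are then multiplied by the same factor. So we may assume that every $K_P$ is $\kappa((t^{1/e}))$ with $e=e_P\ge2$. Then $d_i=1-1/e_{P(i)}\ge\frac12$, and we put $d=\sum_id_i=\sum_P(e_P-1)$.

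For each $P$, one of the $\zeta_i$ may be absorbed into $b_P$. This leaves $\ell^d$ possibilities for $\zeta=(\zeta_i)$, which we call the {\it pattern} of the local section. We now choose coordinates adapted to each pattern.

Put $X_{i,a,j}=t^{L+j}x_{i,a,j}$ and $X_{i,a}(u)=\sum_jX_{i,a,j}u^j$. Fix $P$, and label its branches by $i\in\Z/e\Z$ so that $\sigma_i(t^{1/e})=\omega^it^{1/e}$, with $\omega$ a primitive $e$-th root of unity. For $0\le\alpha<e$, define linear forms $Y_{\alpha,a,j}$ by
$$\sum_{j<k}Y_{\alpha,a,j}u^j\equiv(1+u)^{-\alpha/e}\cdot\frac1e\sum_{i}\omega^{-i\alpha}\zeta_i^{-1}X_{i,a}(u)\pmod{u^k}.$$
Suppose a local section has pattern $\zeta$, and write $b_P=\sum_\alpha t^{\alpha/e}b_\alpha(t)$ with $b_\alpha\in\kappa[[t]]^r$. On its jet we have $X_{i,a}(u)\equiv t^Ly_{i,a}(t+tu)$, so the right side above becomes $t^{L+\alpha/e}\,b_{\alpha,a}(t+tu)$. Hence on such jets
\begin{equation}\label{Yval}
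\nu(Y_{\alpha,a,j})\ge L+j+\alpha/e.
\end{equation}

We do this for every $P$. We give $Y_{\alpha,a,j}$ weight $L+j$ and {\it excess} $\alpha/e$, and we extend the weight $w$ and the excess $c$ additively to monomials. Let $S_m$ be the $\kappa$-span of all monomials in the $X$'s of weight at most $m$. The passage between the $X$'s and the $Y$'s has constant coefficients and does not raise weights in either direction. So for each pattern, the monomials in the $Y$'s of weight at most $m$ form a basis of $S_m$.

For real $b$, let $N_m(b)$ be the number of these monomials with $w+c<b$. This number is the same for all patterns. Let $U_m(b)$ be the set of elements of $S_m\cap V$ which, for every pattern, involve only monomials with $w+c\ge b$. The $U_m(b)$ form a decreasing filtration of the $M(m)$-dimensional $\kappa$-space $S_m\cap V$, and
$${\rm codim}\ U_m(b)\le\min\big(M(m),\ \ell^dN_m(b)\big).$$
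Choose a basis $\Phi_\beta$ adapted to this filtration, and let $b_\beta$ be the largest $b$ with $\Phi_\beta\in U_m(b)$. By (\ref{Yval}), the polynomials $t^{-b_\beta}\Phi_\beta$ are integral on the jets of all local sections. They form our basis, and for it $\gamma(m)=\sum_\beta b_\beta-\sum w$, the second sum being over the monomials in $V_m$.

The expected excess of a random monomial in the $Y$'s is $\bar c=rTd/2$. Comparing each $b_\beta$ with $m+\bar c$, we find
\begin{equation}\label{gamma}
\gamma(m)\ge\bar c\,M(m)+\sum(m-w)-\int_0^\infty\min\big(M(m),\ \ell^dN_m(m+\bar c-y)\big)\,dy.
\end{equation}
The first term on the right has average $\bar c$, and the second has average $\theta/(1-\theta)\ge k-\frac12$.

For the third term, let $s$ be a geometric random variable of ratio $\theta$, independent of the random monomial; it plays the role of $m-w$. Since $\Prob(s>z)\le\theta^z$ for all real $z$, we have
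$$\Big(\prod_i\pi_i\Big)\,\big\langle N_m(m+\bar c-y)\big\rangle=\Prob(s>y+c-\bar c)\le e^{-y/k}\,\E\,e^{-(c-\bar c)/k}.$$
A nonnegative random variable $Z$ satisfies $\E\,e^{-(Z-\E Z)}\le\exp(\frac12\E Z^2)$. The exponent of a variable of weight $w$ has second moment at most $2\theta^w/(1-\theta^w)^2\le2k^2/w^2$. By independence,
$$\log\E\,e^{-(c-\bar c)/k}\le nr\sum_{j\ge0}(L+j)^{-2}\le 2nr/L.$$
Put $B=\ell^de^{2nr/L}/\prod\pi_i\ge1$. As the average of a minimum is at most the minimum of the averages, the integral in (\ref{gamma}) has average at most
$$\int_0^\infty\min(1,Be^{-y/k})\,dy=k\,(1+\log B).$$
Altogether,
$$\langle\gamma\rangle\ge\frac{rTd}2-\frac12-kd\log\ell-k\sum_i\Big(\frac{2r}L+\log\frac1{\pi_i}\Big).$$
Since $d\ge1$ and $d_i\ge\frac12$, this gives (\ref{localeq}). $\Box$

\subsection{Proof of Proposition \ref{local} in characteristic $p$}

To handle wild ramification, we lift to characteristic zero. We may assume that no $\Delta_m$ vanishes. Let $W$ be the ring of Witt vectors of $\kappa$, and let $R=W[[t]]$. Write $\OO_P=\kappa[[z]]$ and $t=\phi_P(z)$, and lift $\phi_P$ to $\tilde\phi_P\in zW[[z]]$. Via $t=\tilde\phi_P(z)$, the ring $R_P=W[[z]]$ is finite and free over $R$. It is \'etale over the localization $R_{(p)}$, because $K_P$ is separable over $\kappa((t))$.

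Hence each $\sigma_i$ lifts uniquely to a map $\tilde\sigma_i$ from $R_{P(i)}$ to the strict henselization of $R_{(p)}$, whose residue field is $\kappa((t))^\sep$. The images generate a finite Galois extension $\tilde F$ of $\Frac(R)$, unramified above $(p)$. Let $\tilde R$ be the integral closure of $R$ in $\tilde F$. Reduction maps $\tilde R$ to elements of $\kappa((t))^\sep$ that are integral over $\kappa[[t]]$.

Lift each $b_P$ to $R_P^{\,r}$ and each $\zeta_i$ to an $\ell$-th root of unity in $W$, and form the corresponding determinants $\tilde\Delta_m\in\tilde F$. Hasse derivatives extend uniquely along \'etale maps. Thus $\tilde\Delta_m$ is integral at all height one primes of $\tilde R$ above $(p)$, and it reduces to $\Delta_m$. The elements $\tilde\delta_i=\tilde\sigma_i(\tilde\phi_{P(i)}'(z))$ are units at these primes, and they reduce to elements of valuation $d_i$. We claim that
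\begin{equation}\label{divineq}
\langle\ord_{\mathfrak q}\tilde\Delta_m\rangle\ge\sum_i\Big(\frac{rT}2-k\lambda_i\Big)\,\ord_{\mathfrak q}\tilde\delta_i
\end{equation}
for every height one prime $\mathfrak q$ of $\tilde R$.

We have just seen this for $\mathfrak q$ above $(p)$. Any other $\mathfrak q$ lies over a point $\tau$ of the open unit disc in an algebraic closure $\kappa'$ of $\Frac(W)$. Taylor expansion at $\tau$ extends to an embedding of $\tilde F$ in an algebraic closure of $\kappa'((t-\tau))$ that induces $\mathfrak q$ and commutes with $d/dt$. Moreover,
$$R_P\otimes_R\kappa'[[t-\tau]]=\prod\kappa'[[z-z_0]],$$
the product being over the solutions $z_0$ of $\tilde\phi_P(z_0)=\tau$ in the open unit disc. The different of each factor is generated by $\tilde\phi_P'(z)$, and our lifted tuples are local sections for these factors. So (\ref{divineq}) is an instance of the characteristic zero case.

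Finally, there are only finitely many distinct $\tilde\Delta_m$. Consider the real vectors $(u_m,v_i)$ such that $\sum u_m\ord_{\mathfrak q}\tilde\Delta_m\ge\sum v_i\ord_{\mathfrak q}\tilde\delta_i$ for all $\mathfrak q$. They form a rational polyhedral cone, which is therefore generated by integer vectors. For an integer vector in the cone, $\prod\tilde\Delta_m^{u_m}\prod\tilde\delta_i^{-v_i}$ lies in the normal domain $\tilde R$, and reducing it gives $\sum u_m\nu(\Delta_m)\ge\sum v_id_i$. This inequality then holds on the whole cone, so (\ref{divineq}) implies (\ref{localeq}). $\Box$

\section{A differential equation for the sections of torsion twists}

We now add up the local estimates. Let $C$ be a curve of genus $g$ over $\kappa$, with function field $K$, and let $t:C\to\P^1$ be separable of degree $n$. Put $F=\kappa(t)$, and let $\sigma_1,\dots,\sigma_n$ be the embeddings of $K$ in $F^\sep$ over $F$.

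Let $\VV$ be a vector bundle of rank $r$ on $C$, with generic fiber identified with $K^r$. By a {\it twisted section} of $\VV$ we mean a tuple
$$s_i=u_i\,\sigma_i(b)\qquad(1\le i\le n),$$
where $b\in H^0(C,\VV(G))$ for a divisor $G$ such that $\ell G=\div(f)$ is principal, and $u_i\in F^\sep$ is any $\ell$-th root of $\sigma_i(f)$.

\begin{theorem}\label{ode}
Suppose that $\deg\VV\ge0$ and $\chi(\VV)=-\mu$. If no nonzero polynomial in $V$, with coefficients in $F^\sep$, vanishes on the jets of all twisted sections of $\VV$, then
$$\mu\,T\le(2g-2+2n)\,k\cdot\frac1n\sum_{i=1}^n\lambda_i.$$
\end{theorem}

\begin{proof}
Applying a M\"obius transformation to $t$ changes the jets by a triangular substitution, so we may assume that $t$ is unramified over $\infty$. By hypothesis, for each $m$ there are $M(m)$ twisted sections such that the determinant $\Delta_m$ of the monomials in $V_m$ at their jets is nonzero. We make the same choice for all $m\ge\sum m_i$. Let $\tilde K$ be a finite Galois extension of $F$ containing the $\sigma_i(K)$ and all of these sections.

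For each point $P$ of $C$, choose $h_P\in\GL_r(K)$, equal to $1$ for almost all $P$, that carries the stalk of $\VV$ at $P$ onto $\OO_{C,P}^{\,r}$. Then $\deg\VV=\sum_P\ord_P\det h_P$.

Let $\nu$ be a place of $\tilde K$, normalized to extend a place of $F$, and let $P(i)$ be the center of $\nu\circ\sigma_i$ on $C$. For a twisted section $s$, put $y_i=\sigma_i(h_{P(i)})s_i$. In each completion $K_P$ we have $f=v_P^\ell$ for some $v_P$, and $v_Ph_Pb$ is integral. Thus $y$ is a local section at $\nu$.

The jets of $y$ and $s$ differ by a triangular substitution. This is the product of a unipotent substitution and the one that applies $\sigma_i(h_{P(i)})$ to each vector $(x_{i,a,j})_a$. Its determinant on $V_m$ is therefore $\prod_i\sigma_i(\det h_{P(i)})^{e_i(m)}$, where $re_i(m)$ is the sum of the degrees in branch $i$ of the monomials in $V_m$. Proposition~\ref{local} now gives
$$\langle\nu(\Delta_m)\rangle+\sum_i\langle e_i\rangle\,\nu(\sigma_i\det h_{P(i)})\ge\sum_id_i(\nu)\Big(\frac{rT}2-k\lambda_i\Big)$$
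at every finite place. The same inequality holds over $\infty$, where the right side is $0$ and the $D^j$ preserve $\kappa[[1/t]]$.

We multiply by the ramification index of $\nu$ over $F$, divide by $[\tilde K:F]$, and sum over $\nu$. The first term disappears by the product formula. For each $i$, the numbers $\nu(\sigma_i\det h_{P(i)})$ sum to $(\deg\VV)/n$, and the $d_i(\nu)$ sum to $(2g-2+2n)/n$ by the Riemann--Hurwitz formula. Since $\langle e_i\rangle\le T$ by Lemma~\ref{prob}(c), and $\deg\VV\ge0$, we obtain
$$T\deg\VV\ge rT(g-1+n)-(2g-2+2n)\,k\cdot\frac1n\sum_i\lambda_i.$$
As $\deg\VV=r(g-1)-\mu$, the theorem follows.
\end{proof}

\section{Random vector bundles with many twisted sections}

Let $C$ now be a curve of genus $g$ over $\F_q$, and let $t:C\to\P^1$ be separable of degree $n$. We apply the notation of Section~3 over $\kappa=\overline\F_q$. We assume that $\rho=g/n$ exceeds a sufficiently large absolute constant, and we take
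$$r=6,\qquad k=\lfloor\rho/\log^3\rho\rfloor,\qquad L=\lceil\log\rho\rceil.$$

\begin{theorem}\label{dense}
There is a set $I$ of branches, omitting at most $16n/\rho^2$ of them, with the following property. Define $V$ by taking $m_i=12k^2L$ for $i\in I$ and $m_i=0$ otherwise. Let $\ell\ne p$, and let $\mu$ be a positive integer such that
$$|\Cl(C)[\ell]|\ge\ell^n\,q^{\,\mu+61g/\log^2\rho}.$$
Then there is a bundle $\VV$ of rank $6$ with $\chi(\VV)=-\mu$ such that no nonzero polynomial in $V$ vanishes on the jets of all twisted sections of $\VV$.
\end{theorem}

We will choose $\VV$ so that its twisted sections realize essentially every Taylor expansion of length $k$ above one place of small degree.

\subsection{The choice of a place}

Let $\delta$ be the least positive integer with $q^\delta\ge\rho^3$, so that $\delta\le5\log\rho$. At least $q^\delta/2$ elements of $\kappa$ have degree exactly $\delta$ over $\F_q$. The sum of all ramification indices of $t$ greater than $1$ is at most $2(2g-2+2n)\le8g$. Hence there is a $\tau$ of degree $\delta$ above which these indices sum to at most $16g/q^\delta\le16n/\rho^2$.

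Fix a valuation $\nu_0$ of $F^\sep$ above $t=\tau$. Let $I$ be the set of $i$ for which $\nu_0\circ\sigma_i$ is centered at an unramified point. Then $I$ omits at most $16n/\rho^2$ branches.

Let $Q$ run over the closed points of $C/\F_q$ that lie above the closed point of $\tau$ and are unramified. The residue field $\F_Q$ contains $\F_q(\tau)$, with $\tau$ the value of $t$, and the completed local ring is $\OO_Q=\F_Q[[t-\tau]]$. The branches $i\in I$ correspond bijectively to pairs consisting of a point $Q=Q(i)$ and an $\F_q(\tau)$-embedding of $\F_Q$ in $\kappa$. The map $\sigma_i$ acts on $\OO_Q$ by applying this embedding to the coefficients.

Put $\mathfrak n=k\sum Q$, so that $\deg\mathfrak n\le k\delta n\le5g/\log^2\rho\le g$. Let
$$\Omega=\prod_Q\big(\OO_Q/(t-\tau)^k\big)^6,\qquad\mbox{so that}\qquad|\Omega|\le q^{30g/\log^2\rho}.$$
Let $\Omega^*\subset\Omega$ consist of the elements whose first coordinate is a unit at every $Q$.

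\subsection{Many vectors with a prescribed Taylor expansion}

By the Weil bound, $C$ has a closed point of every degree at least $4g+3$ (see~\cite[Corollary~5.2.10]{St}). Let $P_0$ be one of degree $30g+6+\mu$. Choose a divisor $H$ of degree $6g$, and for each $\eta\in\Cl(C)[\ell]$ choose a representative $G_\eta$, all supported away from $P_0$ and the points $Q$. Write $\ell G_\eta=\div(f_\eta)$.

There are at most $n$ points $Q$, and each group $\OO_Q^\times/\OO_Q^{\times\ell}$ has order at most $\ell$. So there is a set $A\subset\Cl(C)[\ell]$ with
$$|A|\ge q^{\,\mu+61g/\log^2\rho}$$
on which the classes of $f_\eta$ in these groups are constant. Fix $\eta_0\in A$, and for $\eta\in A$ choose $v_{\eta,Q}\in\OO_Q^\times$ with $v_{\eta,Q}^\ell=f_\eta/f_{\eta_0}$.

We consider pairs $(\eta,b)$ with $\eta\in A$ and $b\in H^0(H+G_\eta)^6$, where sections are taken over $\F_q$. The {\it residue} of such a pair is the class of $(v_{\eta,Q}\,b)_Q$ in $\Omega$.

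\begin{lemma}\label{count}
For each $\omega\in\Omega^*$, there are at least $4\,|\Omega|\,q^{\deg P_0}$ pairs $(\eta,b)$ of residue $\omega$ whose vectors $b$ are pairwise nonproportional over $\F_q(C)$.
\end{lemma}

\begin{proof}
Fix $\eta\in A$. By Riemann--Roch, exactly $q^{6(5g+1)}/|\Omega|$ vectors $b$ give the residue $\omega$. Each of them has a base divisor
$$B(\eta,b)=\min_a\,\div(b_a)+H+G_\eta,$$
which is effective, has degree at most $6g$, and avoids the points $Q$.

Let $B$ be any divisor with these three properties. We claim that $H^0(H+G_\eta-\mathfrak n-B)$ has codimension at least $\frac12\deg B$ in $H^0(H+G_\eta-\mathfrak n)$. If the first divisor has degree at least $2g-1$, the codimension is $\deg B$. Otherwise the first space has dimension at most $g$, while the second has dimension at least $4g+1$. This proves the claim. Hence the proportion of our vectors $b$ with base divisor $B$ is at most $q^{-3\deg B}$.

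Comparing Euler products gives
$$\sum_{B\ge0}q^{-2\deg B}=\zeta_C(2)\le\zeta_{\P^1}(2)^n\le(8/3)^n\le q^{2n}.$$
It follows that at least half of our vectors have a base divisor of degree at most $2n$. It also follows that there are at most $q^{6n}$ effective divisors of degree at most $2n$.

If $b'=\phi b$ and $B(\eta',b')=B(\eta,b)$, then $\div(\phi)=G_\eta-G_{\eta'}$, so $\eta=\eta'$ and $\phi$ is constant. Letting $\eta$ vary, we therefore find at least
$$\frac{|A|\,q^{30g+6}}{2\,|\Omega|\,q^{6n+1}}\ \ge\ \tfrac12\,|\Omega|\,q^{\deg P_0}\,q^{\,g/\log^2\rho-6n-1}$$
pairwise nonproportional vectors. Since $g=n\rho$ and $\rho$ is large, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{dense}}

Choose $c\in\F_{P_0}^{\,6}$ uniformly at random, and say that $(\eta,b)$ {\it survives} if $\sum_ac_ab_a(P_0)=0$.

Fix $\omega\in\Omega^*$, and take two of the pairs $(\eta,b)$, $(\eta',b')$ provided by Lemma~\ref{count}. Some $2\times2$ minor of $(b,b')$ is a nonzero element of $H^0(2H+G_\eta+G_{\eta'})$. It cannot vanish at $P_0$, because $\deg P_0>12g$. Thus $b(P_0)$ and $b'(P_0)$ are linearly independent. So these pairs survive with probability $q^{-\deg P_0}$ each, and the events are pairwise independent.

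The number of survivors among them has mean at least $4|\Omega|$ and variance at most its mean. By Chebyshev's inequality, it is zero with probability at most $1/(4|\Omega|)$. Hence with probability at least $\frac34$, every $\omega\in\Omega^*$ is the residue of a surviving pair. We fix a nonzero $c$ with this property, and define
$$\VV=\ker\Big(\OO_C(H)^6\to\F_{P_0},\quad b\mapsto\sum_ac_ab_a(P_0)\Big).$$
Then $\chi(\VV)=6(5g+1)-\deg P_0=-\mu$, and a surviving pair has $b\in H^0(C,\VV(G_\eta))$.

Fix $\ell$-th roots $u_i^0$ of the $\sigma_i(f_{\eta_0})$. For $i\in I$, the element $u_i^0\sigma_i(v_{\eta,Q(i)})$ is an $\ell$-th root of $\sigma_i(f_\eta)$. So each surviving pair yields a twisted section of $\VV$ with
$$s_i=u_i^0\,\sigma_i(v_{\eta,Q(i)}\,b)\qquad(i\in I).$$

Suppose that a nonzero polynomial in $V$ vanishes on the jets of all of these sections. It involves only the branches in $I$. Multiplication by the $u_i^0$ acts on jets by a triangular substitution, so some nonzero $\Psi\in V$ vanishes on the jets of all the tuples $(\sigma_i(v_{\eta,Q(i)}b))_{i\in I}$. We scale $\Psi$ so that its coefficients are $\nu_0$-integral and one of them is a unit. We then reduce it at $\nu_0$ and multiply by $\prod_{i\in I}x_{i,1,0}$.

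The result is a nonzero polynomial over $\kappa$, of degree at most $12k^2+1<q^\delta$ in each variable. Since every residue in $\Omega^*$ occurs, it vanishes at
$$x_{i,a,j}=\sigma_i(z_{Q(i),a,j})$$
for all choices of $z_{Q,a,j}\in\F_Q$. Identify each $\F_Q$ with a subfield of $\kappa$ by one of its $\F_q(\tau)$-embeddings. These embeddings then become the maps $z\mapsto z^{q^{\delta e}}$ with $0\le e<[\F_Q:\F_q(\tau)]$. By uniqueness of expansions in base $q^\delta$, the substitution produces a nonzero polynomial of degree less than $|\F_Q|$ in each $z_{Q,a,j}$. Such a polynomial cannot vanish for all choices of $z_{Q,a,j}\in\F_Q$. This contradiction proves the theorem. $\Box$

\section{Bounding the $\ell$-rank of the class group}

We now prove Theorem~\ref{main}, with the term $o(1)$ of size $O(\log\log\rho/\log\rho)$, where $\rho=g/n$. If the given function $t$ is a $p$-th power, we may replace it by its $p$-th root, which only increases $\rho$. So we assume that $t$ is separable and that $\rho$ is large.

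\subsection{The case $\ell\ne p$}

We keep the parameters of Section~4, and put
$$\mu=\Big\lfloor\log_q|\Cl(C)[\ell]|-n\log_q\ell-\frac{61g}{\log^2\rho}\Big\rfloor.$$
We claim that
\begin{equation}\label{mubound}
\mu\le\Big(2+O\Big(\frac{\log\log\rho}{\log\rho}\Big)\Big)\frac{g\log\ell}{\log\rho},
\end{equation}
with an absolute implied constant. We may assume that $\mu\ge1$, and we take $V$ and $\VV$ from Theorem~\ref{dense}. The Weil bound $|\Cl(C)|\le(1+\sqrt q)^{2g}$ gives $\mu\le3g$, so $\deg\VV=6(g-1)-\mu\ge0$. Thus Theorem~\ref{ode} applies.

By (\ref{lambda}) and Lemma~\ref{prob}(b),
$$\frac1n\sum_i\lambda_i\le\log\ell+\frac1k+\frac{26}L+24k\cdot\frac{16}{\rho^2}=\log\ell+O\Big(\frac1{\log\rho}\Big).$$
By Lemma~\ref{prob}(a), we have $T/k\ge\log\rho-O(\log\log\rho)$. Also $2g-2+2n\le2g(1+1/\rho)$. Inserting these three estimates in Theorem~\ref{ode} gives (\ref{mubound}).

By the definition of $\mu$,
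$$\rk_\ell\,\Cl(C)\le n+\frac{\log q}{\log\ell}\Big(\mu+1+\frac{61g}{\log^2\rho}\Big)\le\Big(2+O\Big(\frac{\log\log\rho}{\log\rho}\Big)\Big)\frac{g\log q}{\log\rho},$$
as required.

\subsection{The case $\ell=p$}

If $pG=\div(f)$, then $df/f$ is a regular differential fixed by the Cartier operator $\mathcal C$. This defines an injection of $\Cl(C)[p]$ into $H^0(C,\Omega^1)$. Let $U$ be the $\F_q$-span of the image. Fixed vectors of the semilinear map $\mathcal C$ that are independent over $\F_p$ are independent over $\F_q$, so $\dim U=\rk_p\,\Cl(C)$.

The operator $\mathcal C_q=\mathcal C^{\log_pq}$ is the identity on $U$, and it satisfies $\mathcal C_q(\phi^q\omega)=\phi\,\mathcal C_q(\omega)$. For an integer $h\ge0$, consider the linear map
$$U^{h+1}\to H^0\big(C,\Omega^1(hq^h\,t^*\infty)\big),\qquad(\omega_0,\dots,\omega_h)\mapsto\sum_{j=0}^ht^{jq^h}\omega_j.$$
If $(\omega_j)$ lies in the kernel, then applying $\mathcal C_q$ repeatedly gives $\sum_jt^{jq^e}\omega_j=0$ for $e=h,h-1,\dots,0$. The polynomial $\sum_j(\omega_j/dt)X^j$, of degree at most $h$, then has the $h+1$ distinct roots $t^{q^e}$, and so it is zero. The map is therefore injective, and
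$$(h+1)\dim U\le g+nhq^h.$$
Taking the largest $h$ with $q^h\le\rho/\log^2\rho$ gives
$$\rk_p\,\Cl(C)\le\Big(1+O\Big(\frac{\log\log\rho}{\log\rho}\Big)\Big)\frac g{\log_q\rho}.$$
This completes the proof of Theorem~\ref{main}.

\section{Curves whose class groups have large $2$-rank}

We prove Theorem~\ref{sharp} by applying genus theory over a base curve with many points. Put $Q=q^a$, and let $C_0$ be the curve over $\F_q$ defined by
$$x_{j+1}^Q+x_{j+1}=\frac{x_j^Q}{x_j^{Q-1}+1}\qquad(0\le j<i).$$
Garcia and Stichtenoth~\cite{GS} proved the following facts. The map $x_0:C_0\to\P^1$ has degree $Q^i$ and is totally ramified over $\infty$. The genus $g_0$ of $C_0$ is less than $Q^{i+1}$. Every $\alpha\in\F_{Q^2}$ with $\alpha^Q+\alpha\ne0$ splits completely over $\F_{Q^2}$.

The fibers over these $\alpha$ form a reduced $\F_q$-divisor $S$ of degree $N=(Q^2-Q)Q^i$, whose closed points have degree at most $2a$. Let $P_\infty$ be the rational point over $\infty$. By Riemann--Roch, there is a function $f$ with
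$$\div(f)=S+B-(N+g_0)P_\infty,$$
where $B$ is effective of degree $g_0$. Let $C$ be the double cover $y^2=f$ of $C_0$, so that $x_0$ has degree $n=2Q^i$ on $C$.

The branch divisor of this double cover has degree between $N-g_0$ and $N+g_0+1$, and it contains $s\ge(N-g_0)/(2a)$ closed points. Hence
$$2g=(1+O(1/Q))\,Q^{i+2},\qquad g/n\sim Q^2/4,\qquad s\ge(1+O(1/Q))\,g/a.$$

The $s$ ramified closed points of $C$ generate a subgroup of $\Pic(C)/\Pic(C_0)$ killed by $2$. A relation among them comes from a function whose divisor is fixed by the involution. The involution multiplies such a function by a constant, necessarily $\pm1$, so the function lies in $\F_q(C_0)$ or in $y\,\F_q(C_0)$. There is thus at most one nontrivial relation modulo $2$, and the subgroup has rank at least $s-1$. As $\Pic(C)\cong\Cl(C)\times\Z$, we conclude that
$$\rk_2\,\Cl(C)\ge s-2\ge(1+o(1))\frac{2g}{\log_q(g/n)}.$$
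Together with Theorem~\ref{main}, this proves Theorem~\ref{sharp}.

\section{Selmer groups and rational torsion on Jacobians}

\subsection{Proof of Theorem \ref{selmer}}

Theorem~\ref{main} and the trivial bound $2g$ show that every curve satisfies
\begin{equation}\label{allg}
\rk_\ell\,\Cl(C)\ll\frac{g\log q}{\log(2+g/n)},
\end{equation}
and the right side is increasing in $g$.

Let $S$ be the set of places of bad reduction of $E$. There are $O(\sqrt N)$ places of $\F_q(t)$ of degree at most $\frac12\log_qN$, so $|S|\ll N/\log_qN$. The field $K=\F_q(t)(E[\ell])$ has degree less than $\ell^4$ and is unramified outside $S$. It is tamely ramified because $p\ge5$. It is therefore the function field of a curve $C$ of genus $O_\ell(N)$ over an extension of $\F_q$ of degree $O_\ell(1)$. By (\ref{allg}), we have $\rk_\ell\,\Cl(C)\ll_\ell N/\log_qN$.

Selmer classes are unramified outside $S$. Restricting them to $K$ has a kernel of size $O_\ell(1)$, and it yields homomorphisms to $E[\ell]\cong(\Z/\ell\Z)^2$ that are unramified away from the places above $S$. By class field theory, the characters of $K$ of order dividing $\ell$ with this property form a space of dimension at most $\rk_\ell\,\Cl(C)+1+\ell^4|S|$. The theorem follows.

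\subsection{Proof of Theorem \ref{gon}}

In part (a) we have $\rk_\ell\,\Cl(C)=2g$, so Theorem~\ref{main} gives $\log_q(g/n)\le1+o(1)$. Thus $g/n\le q^{1+\epsilon}$ unless $g/n$ is bounded in terms of $\epsilon$.

In part (b), a line bundle of degree $n$ with two independent sections extends to the smooth model of $C$ over $\Z_p$. By semicontinuity it has two independent sections on the special fiber $\overline C$, which therefore has gonality at most $n$. Since $p$ is odd, reduction embeds $\Jac(C)(\Q)_{\rm tors}$ in $\Cl(\overline C)$, and Theorem~\ref{main} applies.

\end{document}
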